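\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gexp}{gexp}
\DeclareMathOperator{\curv}{curv}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\pitwo}{\frac{\pi}{2}}

\begin{document}

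\title{Positive Curvature and Diameter Just Below $\pi/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological part of the diameter rigidity theorem is
stable in the absence of collapse. A simply connected $n$-manifold with
$\sec\geq1$, $\vol\geq v$, and $\diam\geq\pitwo-\epsilon(n,v)$ is
homeomorphic to a sphere, homotopy equivalent to a complex projective
space, an integral cohomology quaternionic projective space, or
diffeomorphic to the Cayley plane. No upper bound for the curvature and
no lower bound for the injectivity radius is assumed. This answers the
noncollapsed topological form of a question of Grove. It follows from a
structure theorem for Alexandrov spaces with $\curv\geq1$ and diameter
$\pitwo$ whose iterated spaces of directions are spheres. Examples show
that the manifolds need not be metrically close to symmetric spaces.
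\end{abstract}

\maketitle

\section*{Introduction}

A complete Riemannian manifold with $\sec\geq1$ and $\diam>\pitwo$ is
homeomorphic to a sphere \cite{GS}. The projective spaces show that the
constant cannot be lowered. By the diameter rigidity theorem of Gromoll
and Grove \cite{GG}, completed by Wilking \cite{Wi}, they are the only
obstacle: a simply connected manifold with $\sec\geq1$ and
$\diam=\pitwo$ is a topological sphere or is isometric to $\CP^{r}$,
$\HP^{r}$, or the Cayley plane $\OP^{2}$. Grove asks in
\cite[section 3]{Gr} whether a manifold whose diameter is only almost
$\pitwo$ must still be diffeomorphic to one of the model spaces.

Our goal is to determine the topology of such manifolds when the volume
is bounded from below.

\begin{thm*}[Diameter Stability]
For $n\geq2$ and $v>0$ there is an $\epsilon=\epsilon(n,v)>0$ with the
following property. If $M$ is a closed simply connected Riemannian
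$n$-manifold with
\[
\sec M\geq1,\qquad\vol M\geq v,\qquad\diam M\geq\pitwo-\epsilon,
\]
then one of the following holds:
\begin{enumerate}
\item $M$ is homeomorphic to $\bbS^{n}$.
\item $M$ is homotopy equivalent to $\CP^{n/2}$, and homeomorphic to it
when $n=4$.
\item $M$ has the integral cohomology ring of $\HP^{n/4}$, and is
diffeomorphic to it when $n=8$.
\item $M$ is diffeomorphic to $\OP^{2}$.
\end{enumerate}
\end{thm*}

In odd dimensions this is a diameter sphere theorem with a constant
below $\pitwo$. When $M$ is not simply connected the theorem applies to
its universal cover, and only the volume of the cover has to be bounded.

Earlier results of this type require control of the local geometry.
Berger \cite{Be} treated even-dimensional manifolds that are almost
$\frac14$-pinched. This was followed by the explicit pinching constants
of Abresch and Meyer \cite{AM} and the smooth classification of Petersen
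and Tao \cite{PT}. The closest predecessor is Durumeric's theorem
\cite{Du}. It restricts the cohomology ring in the same way as above,
but assumes $1\leq\sec\leq K$ together with a lower bound for the
injectivity radius, the latter being automatic in even dimensions. These
hypotheses imply a lower volume bound. They also ensure that limits are
Riemannian manifolds of low regularity. Under our hypotheses the limits
can be singular, even when the manifolds are complex projective spaces
(example \ref{exa:cone}).

We are thus led to Alexandrov spaces with $\curv\geq1$ and
$\diam=\pitwo$. The problem of describing them is raised by Rong and
Wang in \cite{RW}. Without a regularity assumption they need not
resemble projective spaces (example \ref{exa:join}). By a theorem of
Kapovitch \cite{Ka1}, noncollapsed limits of manifolds satisfy the
following purely topological condition.

\begin{defn*}
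An Alexandrov space $X$ is \emph{topologically nice} if all of its
iterated spaces of directions $S_{x}X,\ S_{\xi}S_{x}X,\ldots$ are
homeomorphic to spheres.
\end{defn*}

\begin{thm*}[Cohomological Rigidity]
Let $X^{n}$ be a simply connected, topologically nice Alexandrov space
with $\curv\geq1$ and $\diam X=\pitwo$. Then $X$ is homeomorphic to
$\bbS^{n}$, or homotopy equivalent to $\CP^{n/2}$, or has the integral
cohomology ring of $\HP^{n/4}$ or $\OP^{2}$.
\end{thm*}

This in turn comes from a geometric description that does not depend on
the fundamental group. As in \cite{GG}, two nonempty sets $A,B\subset X$
are \emph{dual} if each consists of all the points at distance $\pitwo$
from the other. Let $P$ be the space of minimal geodesics from $A$ to
$B$, and $P_{b}\subset P$ the set of those that end at $b\in B$.

\begin{thm*}[Dual Fibration]
Let $X^{n}$, $n\geq2$, be a topologically nice Alexandrov space with
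$\curv\geq1$ and $\diam X=\pitwo$, and let $A,B$ be dual sets with
$\dim A\geq\dim B$. If both sets are contractible, then $X$ is
homeomorphic to $\bbS^{n}$. Otherwise:
\begin{enumerate}
\item $A$ and $B$ are closed topological manifolds, where $B$ may be a
point.
\item $X$ is the double mapping cylinder of the end point maps
$A\leftarrow P\rightarrow B$.
\item $P\to B$ is a fiber bundle whose fibers $P_{b}$ are spheres of
dimension $n-\dim B-1$.
\item For each $b\in B$ the map $P_{b}\to A$ is a fiber bundle.
\end{enumerate}
\end{thm*}

\begin{rem*}
Grove's question has no volume hypothesis and asks for a diffeomorphism.
We do not prove that $\epsilon$ is independent of $v$, and we identify
the smooth structure only for $\HP^{2}$ and $\OP^{2}$. The examples in
section 3 illustrate both difficulties.
\end{rem*}

The main idea is taken from Grove and Petersen's study of spaces with
boundary and maximal radius \cite[section 5]{GP2}. They observe that in
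a homology sphere, duality forces the dimensions of a pair of dual
convex sets to be complementary, so that the space is a finite quotient
of a join by \cite{RW}. This cannot be applied to our $X$, as already
the dual sets in $\CP^{r}$ are too small. Instead we apply it in the
spaces of directions along $A$. These turn out to be actual joins, and
this makes it possible to transport minimal geodesics along $A$ through
all of the singular points. Once the resulting fibrations are available
we follow the topological outline of \cite{GG}, where the theorems of
Serre and Browder are used for the same purpose as here.

Section 1 lists the results from Alexandrov geometry that we use. Section
2 covers the elementary properties of dual sets and section 3 contains
examples. The join decomposition is proved in section 4 and the
transport is constructed in section 5. The Dual Fibration Theorem is
completed in section 6, and the other two theorems in section 7.

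\section{Background from Alexandrov Geometry}

General references are \cite{BGP} and \cite{Pe2}. Alexandrov spaces are
complete and finite dimensional. We write $\abs{pq}$ for distance,
$T_{p}X$ for the tangent cone, $S_{p}X$ for the space of directions,
$C_{0}Y$ for the Euclidean cone, and $Y_{1}*Y_{2}$ for the spherical
join. A \emph{segment} is a minimal geodesic. Segments do not branch, and
a segment is determined by its length and initial direction.

A $0$-dimensional space with $\curv\geq1$ is a point or a pair of points
at distance $\pi$. Only the pair is said to have empty boundary. In a
join, each point of $Y_{1}$ is connected to each point of $Y_{2}$ by a
unique segment, and $S_{y}(Y_{1}*Y_{2})=(S_{y}Y_{1})*Y_{2}$ for
$y\in Y_{1}$. In particular, both factors are iterated spaces of
directions of the join. If a finite group $\Gamma$ acts isometrically on
$Y$, then $S_{[y]}(Y/\Gamma)=(S_{y}Y)/\Gamma_{y}$. When the action is
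effective and $\dim Y\geq1$, the action of $\Gamma_{y}$ on $S_{y}Y$ is
also effective.

A closed set $A\subset X$ is \emph{convex} if any two of its points are
joined by a segment of $X$ that lies in $A$. When $\curv X\geq1$ we also
allow a pair of points at distance $\pi$. In this case the set of points
at distance $\geq\pitwo$ from a given set is empty or convex. A convex
set is an Alexandrov space with the same curvature bound. Its blow-up at
$a\in A$ is the subcone $T_{a}A\subset T_{a}X$. If $\dim A\geq1$, then
$S_{a}A\subset S_{a}X$ is convex, and has empty boundary when $A$ does.
The \emph{normal space} is
\[
N_{a}A=\left\{ \xi\in S_{a}X\mid\abs{\xi\eta}\geq\pitwo
\textrm{ for all }\eta\in S_{a}A\right\} .
\]
It is all of $S_{a}X$ when $A$ is a point. It contains the direction of
every segment from $a$ that realizes the distance from $A$ to its other
end point.

We use the following standard facts.
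\begin{enumerate}
\item[(a)] Each $p\in X$ has a neighborhood homeomorphic to $T_{p}X$. In
particular, topologically nice spaces are topological manifolds. A space
with $\curv\geq1$ is contractible if it has boundary, and is a
topological suspension if $\diam>\pitwo$ (\cite{Per}, see also
\cite{Ka2,Pe2}).
\item[(b)] A compact $k$-dimensional Alexandrov space $A$ with empty
boundary has $\tilde{H}_{k}(A;\bbZ_{2})\neq0$ \cite{GP1}.
\item[(c)] If $\dim B=l\geq1$ and $\partial B\neq\emptyset$, then
$T_{b}B=\bbR^{l-1}\times[0,\infty)$ for some $b\in\partial B$. Indeed,
$\partial B$ has dimension $l-1$, while the points whose tangent cones
do not split off $\bbR^{l-1}$ have Hausdorff dimension $\leq l-2$
\cite[section 10]{BGP}.
\item[(d)] For each $p$, almost every point is an interior point of a
segment that starts at $p$ \cite{OS}.
\item[(e)] The gradient flow of a concave function is distance
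nonincreasing. When $\curv X\geq0$, the gradient exponential map
$\gexp_{p}:T_{p}X\to X$ is distance nonincreasing, and
$\gexp_{p}(t\dot{c}(0))=c(t)$ along each unit speed segment $c$ from $p$
\cite[sections 2 and 3]{Pe2}.
\end{enumerate}

We also need three deeper results. The first is the equality case of
hinge comparison.

\begin{thm}[{Grove--Markvorsen \cite{GM}, see also \cite[(1.1.3)]{RW}}]
\label{thm:hinge}
Suppose that the end points of a hinge of two segments in a space with
$\curv\geq1$ are as far apart as those of the hinge in $\bbS^{2}(1)$
with the same sides and angle. Then there is a distance preserving map
of the solid spherical triangle into the space that takes the model
hinge to the given one.
\end{thm}

\begin{thm}[{Rong--Wang \cite[theorem A]{RW}}]
\label{thm:RW}
Let $\curv Z\geq1$, and let $Z_{1},Z_{2}\subset Z$ be convex sets with
empty boundary at distance $\geq\pitwo$ from each other. Then
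$\dim Z_{1}+\dim Z_{2}\leq\dim Z-1$. When equality holds, there is a
finite group $\Gamma$ acting effectively and isometrically on two spaces
$Y_{1},Y_{2}$ with $\curv\geq1$ such that $Z=(Y_{1}*Y_{2})/\Gamma$ and
$Z_{i}=Y_{i}/\Gamma$.
\end{thm}

\begin{thm}[Perel'man \cite{Per,Ka2}, Kapovitch \cite{Ka1}]
\label{thm:limit}
If closed Riemannian $n$-manifolds $M_{i}$ with a common lower sectional
curvature bound converge to a compact $n$-dimensional space $X$, then
$M_{i}$ is homeomorphic to $X$ for large $i$, and $X$ is topologically
nice.
\end{thm}

\section{Dual sets}

Except in the examples, $X$ will from now on be a topologically nice
Alexandrov space of dimension $n\geq2$ with $\curv\geq1$ and
$\diam X=\pitwo$. For $D\subset X$ let $D^{\perp}$ be the set of points
at distance $\pitwo$ from $D$. If $p^{\perp}\neq\emptyset$, then
$p^{\perp}$ and $p^{\perp\perp}$ are dual, so dual pairs exist. We fix
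one and call it $A,B$. Both sets are convex and connected, and
$\abs{ab}=\pitwo$ for all $a\in A$ and $b\in B$.

The first result is an application of Sharafutdinov's retraction on the
cone over $X$.

\begin{prop}
\label{prop:retract}
The set $A$ is a strong deformation retract of $X-B$. If $\dim A\geq1$
and $a\in A$, then $S_{a}A$ is a retract of $S_{a}X-N_{a}A$.
\end{prop}

\begin{proof}
We identify a space $Y$ with the unit sphere in $C_{0}Y$ and write
$\langle tx,y\rangle=t\cos\abs{xy}$ for $x,y\in Y$ and $t\geq0$. Then
$\langle z,y\rangle$ is the limit of $t-\abs{z\,(ty)}$ as $t\to\infty$.
So if a distance nonincreasing map $\Phi:C_{0}Y\to C_{0}Y$ fixes each
point of the ray through $y$, then
\begin{equation}
\langle\Phi(z),y\rangle\geq\langle z,y\rangle
\quad\textrm{for all }z.\label{eq:ray}
\end{equation}

Since $C_{0}X$ has $\curv\geq0$, the Busemann functions
$\langle\cdot,b\rangle$ are convex. Thus
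$f=\max_{b\in B}\langle\cdot,b\rangle$ is convex. It is nonnegative and
its zero set is $C_{0}A$. The gradient flow $\Phi_{s}$ of $-f$ is
distance nonincreasing and fixes $C_{0}A$. For $w\in C_{0}A$ convexity
gives
\[
\frac{d}{ds}\,\frac{1}{2}\abs{\Phi_{s}(z)\,w}^{2}\leq-f(\Phi_{s}(z))
\]
for almost all $s$. Hence each flow line is bounded and accumulates at a
point of $C_{0}A$. As its distance to that point is nonincreasing, it
converges. We obtain a distance nonincreasing retraction
$\Phi_{\infty}:C_{0}X\to C_{0}A$, and by equicontinuity $\Phi_{s}(z)$ is
continuous on $[0,\infty]\times C_{0}X$.

For $x\in X-B$ there is an $a\in A$ with $\langle x,a\rangle>0$. By
(\ref{eq:ray}), $\Phi_{s}(x)$ stays outside $C_{0}B$ for all
$s\in[0,\infty]$. Radial projection to $X$ now gives the deformation.

Next blow up $\Phi_{\infty}$ at $a\in A$. A subsequence converges to a
distance nonincreasing retraction $\bbR\times T_{a}X\to\bbR\times T_{a}A$.
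Restricting to $\{0\}\times T_{a}X$ and projecting yields a distance
nonincreasing retraction $\Psi:T_{a}X\to T_{a}A$. By (\ref{eq:ray}),
$\Psi(\xi)$ is not the vertex when $\xi\in S_{a}X-N_{a}A$. So $\Psi$
followed by radial projection is the second retraction.
\end{proof}

When $X$ is simply connected, and hence orientable, duality and this
proposition give
\begin{equation}
H^{q}(X,A)\simeq H_{n-q}(B),\qquad
H_{q}(X,A)\simeq H^{n-q}(B).\label{eq:duality}
\end{equation}
Coefficients are in $\bbZ$ unless otherwise indicated.

\begin{cor}
\label{cor:sphere}
If $A$ and $B$ are contractible, then $X$ is homeomorphic to $\bbS^{n}$.
\end{cor}

\begin{proof}
The contractible open sets $X-A$ and $X-B$ cover $X$, so $\pi_{1}(X)$ is
free. It is also finite, since the universal cover has $\curv\geq1$.
Thus $X$ is simply connected. By (\ref{eq:duality}) it is a homology
sphere, and the claim follows from the topological Poincar\'e theorem.
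\end{proof}

Let $P$ be the compact space of segments
$\sigma:\left[0,\pitwo\right]\to X$ from $A$ to $B$ with the uniform
topology. For $x\in A\cup B$ let $P_{x}$ be the set of those that have
$x$ as an end point.

\begin{lem}
\label{lem:embed}
Taking the direction at $x$ embeds $P_{x}$ topologically in $S_{x}X$.
\end{lem}

\begin{proof}
We can assume $x\in A$. The map is injective, so only continuity has to
be checked. Let $\sigma_{i}\to\sigma$ and pass to a subsequence so that
the directions $\xi_{i}$ converge to some $\xi$. Hinge comparison gives
\[
\abs{\sigma_{i}(u)\sigma(u)}=\lim_{j}\abs{\sigma_{i}(u)\sigma_{j}(u)}
\leq u\abs{\xi_{i}\xi}.
\]
Thus $\angle(\sigma_{i},\sigma)\to0$ and $\xi$ is the direction of
$\sigma$.
\end{proof}

Accordingly we regard $P_{a}\subset N_{a}A$ and $P_{b}\subset N_{b}B$ as
compact metric spaces with the angle as distance.

\section{Examples}

The first construction shows how much freedom there is in the geometry
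of a topologically nice space with diameter $\pitwo$.

\begin{example}[Quotients of Joins]
\label{exa:quotient}
Let $G=S^{1}$ or $S^{3}$ act freely and isometrically on Riemannian
manifolds $Y_{1},Y_{2}$ that have $\curv\geq1$ and are homeomorphic to
spheres. Set $X=(Y_{1}*Y_{2})/G$ and assume that $\dim X>\dim G+1$. Each
iterated space of directions of $X$ is a unit sphere, one of the $Y_{i}$,
or a join of a unit sphere with one of the $Y_{i}$. Thus $X$ is
topologically nice. The Gysin sequence shows that $X$ has a nonzero cup
square, so it is not a suspension and $\diam X\leq\pitwo$. The sets
$Y_{i}/G$ realize this bound.

When $Y_{2}=G=S^{1}$, the space $X$ is the mapping cone of
$Y_{1}\to Y_{1}/S^{1}$. So the quotient of any free isometric circle
action on a positively curved sphere occurs as a hyperplane in some $X$.
We do not know whether such a quotient has to be homeomorphic to a
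complex projective space.
\end{example}

Some of the singular spaces obtained in this way are limits of
manifolds.

\begin{example}[Singular Limits]
\label{exa:cone}
For $r\geq2$, $c>0$, and $\delta\geq0$ consider the convex hypersurface
\[
Z_{\delta}=\left\{ (z,w,h)\in\bbS^{2r+2}(1)\subset
\bbC^{r}\times\bbC\times\bbR\;\middle|\;
h=\sqrt{\delta^{2}\abs z^{2}+c^{2}\abs w^{2}}\right\} .
\]
The circle acts freely by scalar multiplication on $(z,w)$. For
$\delta>0$ the hypersurface is smooth, and $Z_{\delta}/S^{1}$ is $\CP^{r}$
with a metric that has $\sec\geq1$. As $\delta\to0$ these manifolds
converge without collapse to
\[
Z_{0}/S^{1}=\left(\bbS^{2r-1}(1)*\bbS^{1}(\alpha)\right)/S^{1},
\qquad\alpha=(1+c^{2})^{-1/2}.
\]
This space has diameter $\pitwo$ and cone angle $2\pi\alpha$ along
$\CP^{r-1}$. Thus the isometric conclusion of the diameter rigidity
theorem is not stable. The volume of $Z_{0}/S^{1}$ tends to $0$ with
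$\alpha$, so a lower volume bound also does not follow from the other
hypotheses.
\end{example}

\begin{example}[Spaces That Are Not Manifolds]
\label{exa:join}
The join $\CP^{2}*\CP^{2}$ is simply connected and has empty boundary,
$\curv\geq1$, and $\diam=\pitwo$. Its reduced homology is $\bbZ$,
$\bbZ^{2}$, $\bbZ$ in degrees $5$, $7$, $9$.
\end{example}

\section{Joins from Topology}

We now show that the tangent cones of $X$ split along a dual set without
boundary. The first lemma is used to remove the finite group in theorem
\ref{thm:RW}.

\begin{lem}
\label{lem:group}
Let a finite group $\Gamma$ act effectively and isometrically on each of
two spaces $Y_{1},Y_{2}$ with $\curv\geq1$. If both quotients
$Y_{i}/\Gamma$ have empty boundary, and $(Y_{1}*Y_{2})/\Gamma$ is
topologically nice and homeomorphic to a sphere, then $\Gamma$ is
trivial.
\end{lem}

\begin{proof}
We use induction on $\dim Y_{1}+\dim Y_{2}$. If $\dim Y_{i}=0$, then
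$Y_{i}/\Gamma$ has two points. Hence $\Gamma$ acts trivially on $Y_{i}$
and is trivial.

Assume that both dimensions are positive and let $y\in Y_{1}$. The group
$\Gamma_{y}$ acts effectively on $S_{y}Y_{1}$ and on $Y_{2}$, and
\[
\left((S_{y}Y_{1})*Y_{2}\right)/\Gamma_{y}
=S_{[y]}\left((Y_{1}*Y_{2})/\Gamma\right)
\]
is a topologically nice sphere. The quotient
$(S_{y}Y_{1})/\Gamma_{y}=S_{[y]}(Y_{1}/\Gamma)$ has empty boundary. So
does $Y_{2}/\Gamma_{y}$. To see this, recall that a space has boundary
exactly when one of its $0$-dimensional iterated spaces of directions is
a single point. For $Y_{2}/\Gamma_{y}$ these are the quotients of the
$0$-dimensional iterated spaces of directions of $Y_{2}$ by their
stabilizers in $\Gamma_{y}$. If one of them were a point, then so would
be the quotient by the larger stabilizer in $\Gamma$.

By induction $\Gamma_{y}$ is trivial. The same holds for $y\in Y_{2}$, so
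$\Gamma$ acts freely on $Y_{1}*Y_{2}$. The join is connected and the
quotient is a sphere of dimension $\geq3$. Thus $\Gamma$ is trivial.
\end{proof}

The next proof is the dimension count of \cite[section 5]{GP2}, carried
out in $S_{a}X$. The sets $S_{a}A$ and $N_{a}A$ are not known in advance
to be dual, but the retraction in proposition \ref{prop:retract} is all
that the count requires.

\begin{prop}
\label{prop:join}
If $\dim A\geq1$ and $\partial A=\emptyset$, then
\[
S_{a}X=S_{a}A*N_{a}A
\]
for all $a\in A$, and both factors are homeomorphic to spheres. In
particular, $A$ is a closed topological manifold.
\end{prop}

\begin{proof}
Set $Z=S_{a}X$, $N=N_{a}A$, and $k=\dim A$. The set $N$ is nonempty as it
contains $P_{a}$, and so it is convex. We have
$\tilde{H}_{k-1}(S_{a}A;\bbZ_{2})\neq0$, and $S_{a}A$ is a retract of
$Z-N$. Alexander duality in the $(n-1)$-sphere $Z$ gives
\[
\tilde{H}^{n-k-1}(N;\bbZ_{2})\simeq\tilde{H}_{k-1}(Z-N;\bbZ_{2})\neq0.
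\]
It follows that $\dim N\geq n-k-1$. It also follows that $N$ is not
contractible and therefore has empty boundary. Consequently the pair
$S_{a}A,N$ satisfies equality in theorem \ref{thm:RW}, and the group is
trivial by lemma \ref{lem:group}. Both factors are iterated spaces of
directions of $X$, hence spheres. The last claim follows from (a).
\end{proof}

\begin{rem}
For souls of codimension two, related join structures are obtained from
topological regularity in \cite{Li} and \cite{RW2}.
\end{rem}

\section{Holonomy}

In this section we assume that $\dim A\geq1$ and $\partial A=\emptyset$.
The aim is to show that $P\to A$ is locally trivial. For
$0\leq\ell\leq\pitwo$ let $\Delta_{\ell}\subset\bbS^{2}(1)$ be the
triangle of points $(t,u)$ with longitude $t\in[0,\ell]$ and latitude
$u\in\left[0,\pitwo\right]$.

\begin{lem}
\label{lem:lift}
For each unit speed segment $\gamma:[0,\ell]\to A$ and each
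$\sigma\in P_{\gamma(0)}$ there is a unique distance preserving map
$T:\Delta_{\ell}\to X$ with $T(t,0)=\gamma(t)$ and $T(0,u)=\sigma(u)$.
\end{lem}

\begin{proof}
Assume $\ell>0$ and let $a=\gamma(0)$. By proposition \ref{prop:join} the
directions of $\gamma$ and $\sigma$ are joined by a unique segment in
$S_{a}X$, and this segment has length $\pitwo$. The distance between
$\gamma(\ell)$ and $\sigma\left(\pitwo\right)$ is $\pitwo$, as it is for
the model hinge. So $T$ exists by theorem \ref{thm:hinge}.

Any such $T$ maps the directions of $\Delta_{\ell}$ at $(0,0)$
isometrically onto the segment in $S_{a}X$ just mentioned. This
determines $T$ on all segments from $(0,0)$, and these cover
$\Delta_{\ell}$.
\end{proof}

The curves $\sigma_{t}=T(t,\cdot)$ belong to $P_{\gamma(t)}$ and have the
same end point in $B$ as $\sigma$. Define
\[
h_{\gamma}:P_{\gamma(0)}\to P_{\gamma(\ell)},\qquad
h_{\gamma}(\sigma)=\sigma_{\ell}.
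\]
Uniqueness shows that $h_{\gamma}$ is a bijection whose inverse comes
from the reversed segment. Together with the Arzel\`a--Ascoli theorem it
also shows that $h_{\gamma}(\sigma)$ is jointly continuous in $\gamma$
and $\sigma$. This includes constant $\gamma$, for which $h_{\gamma}$ is
the identity.

The next argument is modeled on the construction of parallel translation
in \cite{Pe1}.

\begin{lem}
\label{lem:angle}
For $\sigma,\sigma'\in P_{\gamma(0)}$ the angle
$\theta(t)=\angle(\sigma_{t},\sigma'_{t})$ at $\gamma(t)$ is constant on
$(0,\ell)$.
\end{lem}

\begin{proof}
Fix $0<s<t<\ell$ and a small $u>0$. Let $R$ be the length of the segment
in $\Delta_{\ell}$ from $(0,0)$ to $(t,u)$. This segment passes through a
point $(s,v)$, at distance $\rho$ from $(0,0)$, where
\[
\frac{\tan v}{\sin s}=\frac{\tan u}{\sin t}.
\]
Its images in the two triangles determined by $\sigma$ and $\sigma'$ are
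segments from $\gamma(0)$. Monotonicity of comparison angles gives
\[
\frac{\sin\left(\frac{1}{2}\abs{\sigma_{s}(v)\sigma'_{s}(v)}\right)}{\sin\rho}
\geq
\frac{\sin\left(\frac{1}{2}\abs{\sigma_{t}(u)\sigma'_{t}(u)}\right)}{\sin R}.
\]
As $u\to0$ we have $\rho\to s$ and $R\to t$, and the numerators are
$v\sin\frac{\theta(s)}{2}+o(u)$ and $u\sin\frac{\theta(t)}{2}+o(u)$. Thus
$\theta(s)\geq\theta(t)$. Reversing $\gamma$ gives the opposite
inequality.
\end{proof}

The lemma says nothing about the ends of $\gamma$. We get around this by
choosing a generic base point.

\begin{lem}
\label{lem:base}
There is a point $o\in A$ such that $h_{\gamma'}^{-1}\circ h_{\gamma}$ is
an isometry of $P_{o}$ whenever $\gamma,\gamma'$ are segments in $A$ from
$o$ to a common end point.
\end{lem}

\begin{proof}
Call $(p,q)\in A\times A$ \emph{good} if each of the two points is
interior to a segment in $A$ that starts at the other. There is then only
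one segment from $p$ to $q$, and we denote its transport by $h_{pq}$.
Applying lemma \ref{lem:angle} to the two extensions of this segment
shows that $h_{pq}$ is an isometry.

The good pairs form a Borel set, which has full measure by (d) and
Fubini's theorem. Choose $o$ so that $(o,q)$ is good for almost all $q$.
The pairs $(q,q')$ for which $(o,q)$, $(o,q')$, and $(q,q')$ are all good
then have full measure, and so are dense.

Let $\gamma,\gamma'$ have length $\ell>0$ and let $t_{i}\nearrow\ell$. The
segments from $o$ to $\gamma(t_{i})$ and to $\gamma'(t_{i})$ are unique.
So we can choose pairs $(q_{i},q'_{i})$ as above, close enough to
$(\gamma(t_{i}),\gamma'(t_{i}))$ that the segments from $o$ to $q_{i}$ and
$q'_{i}$ converge to $\gamma$ and $\gamma'$. Then $\abs{q_{i}q'_{i}}\to0$,
and the isometries
\[
h_{oq'_{i}}^{-1}\circ h_{q_{i}q'_{i}}\circ h_{oq_{i}}
\]
converge pointwise to $h_{\gamma'}^{-1}\circ h_{\gamma}$. By lemma
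\ref{lem:embed} the limit is an isometry.
\end{proof}

Segments in $A$ need not be unique even locally, so the maps $h_{\gamma}$
do not directly give a trivialization. Instead we assemble them into a
space with a free action of a compact group and use the standard
approximation by Lie groups.

\begin{prop}
\label{prop:bundle}
The map $P\to A$ is a fiber bundle, and so is its restriction
$P_{b}\to A$ for each $b\in B$.
\end{prop}

\begin{proof}
Let $G$ be the compact metrizable group of all isometries of $P_{o}$ and
set
\[
Q=\left\{ h_{\gamma}\circ g\mid g\in G,\ \gamma
\textrm{ a segment in }A\textrm{ starting at }o\right\} .
\]
This is a compact set of maps $P_{o}\to P$ in the uniform topology. Each
of its elements is a bijection onto some $P_{a}$, so there is a
continuous surjection $Q\to A$. The group $G$ acts freely on $Q$ from the
right, and by lemma \ref{lem:base} the orbits are the fibers of this map.
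Thus $Q/G=A$.

All of this remains true if $G$ is replaced by the closed subgroup of
isometries that preserve the end point map $P_{o}\to B$, since the maps
$h_{\gamma'}^{-1}\circ h_{\gamma}$ lie in this subgroup. We make this
replacement. Every element of $Q$ then preserves end points in $B$.

By the Peter--Weyl theorem there are closed normal subgroups
$G=L_{0}\supset L_{1}\supset\cdots$ with trivial intersection such that
each $G/L_{j}$ is a Lie group. The map $Q/L_{j+1}\to Q/L_{j}$ is the orbit
map of a free action of the compact Lie group $L_{j}/L_{j+1}$. By
Gleason's theorem it is a principal bundle \cite[II.5.8]{Bre}. Let
$U\subset A$ be open and contractible. The inclusion $U\to A=Q/L_{0}$ can
then be lifted successively to each $Q/L_{j}$. As $Q$ is the inverse limit
of these quotients, we obtain a continuous section $s:U\to Q$. The map
\[
U\times P_{o}\to\bigcup_{a\in U}P_{a},\qquad
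(a,\sigma)\mapsto s(a)(\sigma),
\]
is a proper continuous bijection and hence a homeomorphism. Since it
preserves end points in $B$, it restricts to a trivialization of $P_{b}$
over $U$ with fiber $P_{o}\cap P_{b}$.
\end{proof}

\section{Dual Fibrations}

So far $P_{b}$ could be a small and irregular subset of $N_{b}B$. As in
the Riemannian case \cite{GG}, this is ruled out by a loop space
argument.

\begin{lem}
\label{lem:essential}
Assume that $\dim A\geq1$ and $\partial A=\emptyset$. For every $b\in B$
the inclusion $P_{b}\subset S_{b}X-S_{b}B$ is not null-homotopic.
\end{lem}

\begin{proof}
Suppose that it is, and let $D\subset S_{b}X-S_{b}B$ be the compact image
of a null-homotopy. We claim that $\gexp_{b}(\delta D)$ misses $B$ for
small $\delta>0$. If not, there are $\delta_{i}\to0$ and
$\xi_{i}\to\xi\in D$ with $y_{i}=\gexp_{b}(\delta_{i}\xi_{i})\in B$. For any
segment $c$ from $b$ with direction $\eta$, fact (e) gives
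\[
\abs{y_{i}\,c(\delta_{i})}\leq\delta_{i}\abs{\xi_{i}\eta}
\]
when $i$ is large. Such directions $\eta$ are dense. Hence $y_{i}\to\xi$
under the convergence $(\delta_{i}^{-1}X,b)\to T_{b}X$. This implies that
$\xi\in S_{b}B$, a contradiction.

It follows that the map $P_{b}\to X-B$ given by
$\sigma\mapsto\sigma\left(\pitwo-\delta\right)$ is null-homotopic. Sliding
along the segments deforms it to the projection $P_{b}\to A$. Since $A$ is
a retract of $X-B$, this projection is null-homotopic as a map into $A$.
Its homotopy fiber is therefore $P_{b}\times\Omega A$. By proposition
\ref{prop:bundle} the homotopy fiber is also equivalent to the actual
fiber, which is compact. Thus $\Omega A$ is dominated by a compact space.
As $\Omega A$ has the homotopy type of a CW complex, it is dominated by a
finite complex, and $H_{*}(\Omega A)$ is finitely generated.

In particular, $\pi_{1}(A)$ is finite. The universal cover $\tilde{A}$ is
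then a closed simply connected manifold of positive dimension. By Serre's
theorem \cite{Se}, $\Omega\tilde{A}$ has homology in infinitely many
degrees. This is a contradiction, as $\Omega\tilde{A}$ is a component of
$\Omega A$.
\end{proof}

\begin{prop}
\label{prop:normal}
Assume that $\dim A\geq1$ and $\partial A=\emptyset$. Then $B$ is a point
or has empty boundary. Moreover, for all $b\in B$ we have $P_{b}=N_{b}B$,
and this space is a sphere of dimension $n-\dim B-1$.
\end{prop}

\begin{proof}
Suppose that $l=\dim B\geq1$ and $\partial B\neq\emptyset$. Choose $b$ as
in (c). The splitting theorem gives $T_{b}X=\bbR^{l-1}\times C_{0}Z$, and
$T_{b}B$ is the product of $\bbR^{l-1}$ with the ray through some $z\in Z$.
The space $Z$ is an iterated space of directions of $X$, hence a sphere.
Now
\[
P_{b}\subset N_{b}B\subset Z-\{z\}\subset S_{b}X-S_{b}B,
\]
and $Z-\{z\}$ is contractible. This contradicts lemma
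\ref{lem:essential}.

If $B$ is a point, then $N_{b}B=S_{b}X$. Otherwise proposition
\ref{prop:join} applies to $B$. In both cases $N_{b}B$ is a sphere of the
stated dimension. A proper subset of it lies in the complement of a point,
which is contractible. So lemma \ref{lem:essential} shows that
$P_{b}=N_{b}B$.
\end{proof}

We can now prove the Dual Fibration Theorem.

\begin{thm}
\label{thm:dual}
Let $\dim A\geq\dim B$. If $A$ and $B$ are contractible, then $X$ is
homeomorphic to $\bbS^{n}$. Otherwise $A$ and $B$ are closed topological
manifolds, $\dim A\geq1$, and $X$ is the double mapping cylinder of
$A\leftarrow P\rightarrow B$. Moreover, $P\to B$ is a fiber bundle with
fiber $\bbS^{n-\dim B-1}$, and each $P_{b}\to A$ is a fiber bundle.
\end{thm}

\begin{proof}
The first statement is corollary \ref{cor:sphere}. A dual set that is not
contractible has positive dimension and empty boundary. By proposition
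\ref{prop:normal} the other set is then a point or has empty boundary as
well. So $\dim A\geq1$ and $\partial A=\emptyset$, and both sets are
closed manifolds by proposition \ref{prop:join}. Proposition
\ref{prop:bundle}, applied to $A$ and also to $B$ when $\dim B\geq1$,
gives the bundle structures. Proposition \ref{prop:normal} identifies the
fibers of $P\to B$.

For $x\notin B$ take a shortest segment from $B$ to $x$, starting at $b$.
Its direction lies in $N_{b}B=P_{b}$, so it is part of an element of $P$.
Thus the evaluation map $P\times\left[0,\pitwo\right]\to X$ is onto.
Suppose that $\sigma(u)=\sigma'(u')$. Both $u$ and $u'$ are the distance
from this point to $A$, so $u=u'$. If $0<u<\pitwo$, then following $\sigma$
up to time $u$ and $\sigma'$ afterwards gives a segment. As segments do not
branch, $\sigma=\sigma'$. Evaluation therefore induces a continuous
bijection from the double mapping cylinder to $X$. By compactness it is a
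homeomorphism.
\end{proof}

\section{Cohomological rigidity and Grove's problem}

Browder's theorem on fiberings of spheres is stated for polyhedra, and our
base and fiber do not come with triangulations. We therefore derive the
version that is needed from his theorem on $H$-spaces
\cite[section 5]{Br}: a connected $H$-space with finitely generated total
homology that is a rational homology sphere has the weak homotopy type of
$\bbS^{1}$, $\bbS^{3}$, $\bbS^{7}$, $\RP^{3}$, or $\RP^{7}$.

\begin{lem}
\label{lem:browder}
Let $\bbS^{m}\to A$, $m\geq2$, be a fiber bundle over a closed simply
connected topological manifold of dimension $k\geq1$. Then the fiber $F$ is
contractible or homotopy equivalent to $\bbS^{1}$, $\bbS^{3}$, or
$\bbS^{7}$.
\end{lem}

\begin{proof}
The fiber is connected and is a compact neighborhood retract in
$\bbS^{m}$. So it has the homotopy type of a CW complex and finitely
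generated total homology. Its inclusion in $\bbS^{m}$ is null-homotopic,
and hence
\[
\Omega A\simeq F\times\Omega\bbS^{m}.
\]
As observed in \cite{SW}, this makes $F$ an $H$-space. By Hopf's theorem it
is rationally a product of $\nu$ odd-dimensional spheres. The splitting
shows that the rational homotopy of $A$ has dimension $1$ in odd degrees and
finite dimension $\geq\nu$ in even degrees. For a rationally elliptic space
the even part is at most as large as the odd part \cite[section 32]{FHT}.
Thus $\nu\leq1$.

If $\nu=0$, then $\chi(F)=1$. By Borel's structure theorem for Hopf
algebras, $H^{*}(F;\bbZ_{p})$ is trivial or has Euler characteristic
divisible by $p$. So $F$ is acyclic. Being an $H$-space, it is
contractible.

If $\nu=1$, it remains to exclude $F\simeq\RP^{2h-1}$ with $h=2,4$. Consider
the cohomology spectral sequence with coefficients in $\bbZ_{2}$. The
generator $z\in H^{1}(F;\bbZ_{2})$ is transgressive. So is $w=z^{h}$, which
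is an iterated Steenrod square of $z$. Let $R_{j}$ be the sum of the rows
$0,\ldots,h-1$ of $E_{j}$. Since $d_{j}w=0$ for $j\leq h$, induction shows
that
\[
E_{j}=R_{j}\oplus wR_{j}\quad\textrm{for }j\leq h+1,
\]
with multiplication by $w$ injective on $R_{j}$. The differential $d_{h+1}$
from row $h$ to row $0$ is thus multiplication by an element of positive
degree in the nonzero finite dimensional algebra $E_{h+1}^{*,0}$. It has a
nonzero kernel. This kernel survives, since no $d_{j}$ with $j\geq h+1$
enters row $h$ and none with $j>h+1$ leaves it. The corners $E_{2}^{0,0}$
and $E_{2}^{k,2h-1}$ also survive. This gives three independent classes in
$H^{*}(\bbS^{m};\bbZ_{2})$, which is impossible.
\end{proof}

The next result is the Cohomological Rigidity Theorem.

\begin{thm}
\label{thm:cohomology}
If $X$ is simply connected, then it is homeomorphic to $\bbS^{n}$, or
homotopy equivalent to $\CP^{n/2}$, or has the integral cohomology ring of
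$\HP^{n/4}$ or $\OP^{2}$.
\end{thm}

\begin{proof}
We can assume that $n\geq4$ and that the second case of theorem
\ref{thm:dual} holds. Set
\[
k=\dim A\geq l=\dim B,\qquad m=n-l-1,
\]
and fix $b\in B$. The sphere $P_{b}=\bbS^{m}$ fibers over $A$, so
$m\geq k\geq l$. As $m+l=n-1\geq3$, we have $m\geq2$. Hence $P$ is connected
and $\pi_{1}(P)\simeq\pi_{1}(B)$. Van Kampen's theorem for the double
mapping cylinder now gives $\pi_{1}(A)\simeq\pi_{1}(X)=1$. Thus lemma
\ref{lem:browder} applies to the fiber $F$ of $P_{b}\to A$.

Let $K\subset X$ be the union of the segments in $P_{b}$. It contains $A$
and is the mapping cone of $P_{b}\to A$. Note also that by
(\ref{eq:duality})
\begin{equation}
H^{q}(X,A)=0\quad\textrm{and}\quad H_{q}(X,A)=0
\quad\textrm{for }q\leq m.\label{eq:range}
\end{equation}

If $F$ is contractible, then so is $K$. For $q\leq m$ the map
$H_{q}(A)\to H_{q}(X)$ is onto and factors through $H_{q}(K)$. So
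$H_{q}(X)=0$ for $0<q\leq m$. Since $2m\geq n-1$, Poincar\'e duality shows
that $X$ is a homology sphere. It is then homeomorphic to $\bbS^{n}$.

Otherwise $F\simeq\bbS^{d-1}$ with $d=2,4,8$. The Gysin sequence shows that
$m=k+d-1$ and
\[
H^{*}(A)=\bbZ[e]/(e^{r+1}),\qquad k=rd,
\]
where $e$ is the Euler class. The space $K$ is the Thom space of the
fibration. Hence $H^{*}(K)=\bbZ[y]/(y^{r+2})$, where the Thom class $y$
restricts to $e$. By (\ref{eq:range}) and $H^{m}(A)=0$, the restriction
$H^{q}(X)\to H^{q}(A)$ is an isomorphism for $q\leq m$. Let $x\in H^{d}(X)$
correspond to $e$. It restricts to $y$ on $K$, so $x^{r+1}$ restricts to a
generator of $H^{m+1}(K)\simeq\bbZ$.

For $q>m$ we have $n-q\leq l<m$, and therefore
\[
H^{q}(X)\simeq H_{n-q}(X)\simeq H_{n-q}(A).
\]
Taking $q=m+1$ shows that $H_{l}(A)\neq0$. So $l=sd$ with $s\leq r$, and
$n=(r+s+1)d$. It follows that $H^{q}(X)$, $0\leq q\leq n$, is $\bbZ$ when
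$d$ divides $q$ and vanishes otherwise. The class $x^{r+1}$ generates
$H^{m+1}(X)$ and the class $x^{s}$ generates $H^{l}(X)$. By Poincar\'e
duality their product generates $H^{n}(X)$. All lower powers of $x$ are then
generators as well, i.e.,
\[
H^{*}(X)=\bbZ[x]/(x^{n/d+1}),\qquad n/d\geq2.
\]

When $d=2$, the map $X\to\CP^{\infty}$ that classifies $x$ deforms into
$\CP^{n/2}$, and the result is a homotopy equivalence. When $d=8$, the Adem
relation $\mathcal{P}^{4}=\mathcal{P}^{1}\mathcal{P}^{3}$ modulo $3$ and
$H^{20}(X;\bbZ_{3})=0$ give $x^{3}=\mathcal{P}^{4}x=0$ modulo $3$. Thus
$n=16$.
\end{proof}

Finally we obtain the Diameter Stability Theorem.

\begin{thm}
For $n\geq2$ and $v>0$ there is an $\epsilon>0$ such that any closed simply
connected Riemannian $n$-manifold $M$ with $\sec\geq1$, $\vol\geq v$, and
$\diam\geq\pitwo-\epsilon$ is homeomorphic to $\bbS^{n}$, homotopy
equivalent to $\CP^{n/2}$, an integral cohomology $\HP^{n/4}$, or
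diffeomorphic to $\OP^{2}$. In the second case $M$ is homeomorphic to
$\CP^{2}$ if $n=4$. In the third it is diffeomorphic to $\HP^{2}$ if $n=8$.
\end{thm}

\begin{proof}
We first show that for small $\epsilon$ the manifold satisfies the
conclusion of theorem \ref{thm:cohomology}. If not, there are counterexamples
$M_{i}$ with $\diam M_{i}\geq\pitwo-\frac{1}{i}$. They are not spheres, so
$\diam M_{i}\leq\pitwo$ by \cite{GS}. A subsequence converges to an
Alexandrov space $X$ with $\curv\geq1$ and $\diam X=\pitwo$. The volume
bound implies that $\dim X=n$. By theorem \ref{thm:limit}, $X$ is
topologically nice and homeomorphic to $M_{i}$ for large $i$. This
contradicts theorem \ref{thm:cohomology}.

It remains to consider the projective planes. A smooth manifold that is
homotopy equivalent to $\CP^{2}$ is homeomorphic to it by \cite{Fr}. Suppose
that $M$ has the cohomology of $\HP^{2}$ or $\OP^{2}$. By the classification
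of Eells and Kuiper, as completed by Kramer and Stolz
\cite[corollary B and section 1]{KS}, the diffeomorphism type of $M$ is
determined by an integer $t\geq0$, and
\[
\abs{\hat{A}(M)}=\frac{t(t+1)}{56}\ \textrm{ when }n=8,\qquad
\abs{\hat{A}(M)}=\frac{t(t+1)}{16256}\ \textrm{ when }n=16.
\]
Since $M$ is spin and has positive scalar curvature, Lichnerowicz's theorem
gives $t=0$. The same argument applies to the standard plane, so the two
manifolds are diffeomorphic.
\end{proof}

\end{document}
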